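# Smooth time changes of almost every nilflow are trivial or polynomially mixing of all orders

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that for almost every nilflow on any compact nilmanifold, every smooth time change is either smoothly conjugate to the nilflow or mixing of all orders at a polynomial rate. An explicit quadratic form decides between the two cases. We also construct a Diophantine nilflow for which this dichotomy fails.

## 1. Introduction

Let $G$ be a connected, simply connected, non-abelian nilpotent Lie group with Lie algebra $\mathfrak g$. Let $M=\Gamma\backslash G$ be a compact quotient with Haar probability measure $\mu$. Each $X\in\mathfrak g$ generates a nilflow $\phi_t(x)=xe^{tX}$. For $h\in C^\infty(M)$ put
$$S_Th=\int_0^Th\circ\phi_t\,dt,\qquad \sigma^2(h)=\lim_{T\to\infty}\frac1T\|S_T(h-\mu(h))\|_2^2 .$$
Let $f\in C^\infty(M)$ be positive, with $\mu(f)=1$. The *time change* $\psi_t$ is the flow of $V=X/f$, and it preserves $\nu=f\mu$. It is smoothly (measurably) *trivial* if $f-1=Xu$ with $u$ smooth (measurable). In that case it is smoothly (measurably) conjugate to $\phi$, so it is not weakly mixing.

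### Previous results

- Avila, Forni and Ulcigrai [AFU], Ravotti [Ra], and Avila, Forni, Ravotti and Ulcigrai [AFRU] treated Heisenberg, quasi-abelian filiform and general ergodic nilflows respectively. They proved that a time change is measurably trivial or mixing, provided $f$ lies in a special dense class modelled on trigonometric polynomials. No rate is obtained.
- In dimension three, and for a generic set of $f$, Forni and Kanigowski [FK1] proved decay of correlations. The rate is polynomial for $X$ of bounded type, a null set. For almost every $X$ it is $t^{-1/(1+\log^\delta t)}$, with $\delta>1/2$.
- In dimension three and for bounded type, Forni and Kanigowski [FK2] proved that every non-trivial time change has Ratner's property. Hence those that are mixing are mixing of all orders.
- Kanigowski and Ravotti [KR] gave a criterion for multiple mixing of shearing flows. They announced a plan to apply it to the mixing flows of [AFRU].

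Four problems are posed in [AFRU]:

1. Is every measurably non-trivial smooth time change mixing? This was open even in dimension three. See also [KL, Question 2].
2. Describe the measurably trivial time changes effectively in higher step.
3. Prove quantitative mixing in higher step.
4. Prove mixing of all orders.

### New results

We solve all four problems for almost every nilflow.

**Theorem A.** *There is a set of full Lebesgue measure in $\mathfrak g$ such that, for every $X$ in it and every positive $f\in C^\infty(M)$ with $\mu(f)=1$, the limit $\sigma^2(f)$ exists and the following holds.*

1. *If $\sigma(f)=0$, the time change is smoothly trivial.*
2. *If $\sigma(f)>0$, then for every $r\ge2$ there are $C,c,n>0$ such that*
$$\Big|\int\prod_{l=1}^rh_l\circ\psi_{t_l}\,d\nu-\prod_{l=1}^r\nu(h_l)\Big|\le C\Delta^{-c}\prod_{l=1}^r\|h_l\|_{C^n}\tag{Mix$_r$}$$
*for all smooth $h_l$ and all times with $\Delta=\min_{l\ne l'}|t_l-t_{l'}|\ge1$.*

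For such $X$, measurable triviality, smooth triviality, absence of weak mixing and $\sigma(f)=0$ are therefore equivalent. By Lemma 1, the last condition defines a closed subspace of infinite codimension.

One cannot replace "almost every" by the usual Diophantine condition on the frequencies of the toral factor.

**Theorem B.** *There is a Diophantine nilflow on a five-dimensional Heisenberg nilmanifold all of whose smooth time changes are measurably trivial, although they are not all smoothly trivial.*

The set of $X$ in Theorem A comes from a Borel–Cantelli argument and is not explicit. The exponent $c$ may depend on $f$. We do not address Ratner's property, disjointness or the spectral type.

### Method

The main step is the small-ball estimate $\mu(|S_Tg|\le 2T^{2/5})\le CT^{-c}$. In [FK2], renormalization and bounded type give two-sided bounds on ergodic integrals at every point and every scale. No renormalization is known in higher step. We prove instead that such bounds hold at a positive proportion of dyadic scales, outside an exponentially small set of points.

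Perturbing the point and the generator multiplies the integrand by a quadratic phase. The $L^4$ orthogonality argument of Fefferman and Córdoba for the parabola [Fe] then compares quadratic variations at different meshes, in the spirit of [GMW]. Mean porosity [KoR] turns the good scales into the small-ball estimate. The deduction of mixing uses Marcus's shearing idea [Ma], as developed in [AFU, AFRU, KR], and a lifting step in the spirit of [AFRU] and Rudolph [Ru].

## 2. Preliminaries

Write $e(u)=\exp(2\pi iu)$ and $R_ah(x)=h(xa)$. Elements of $\mathfrak g$ act as left-invariant vector fields, which preserve $\mu$. The positive constants $c,C$ may change from line to line. The symbol $\|h\|_*$ denotes a $C^n$ norm, where $n$ is independent of $h$ and may increase from line to line.

Let $\mathfrak g=\mathfrak g_1\supset\mathfrak g_2\supset\cdots$ be the lower central series, and let $M_k=M/\exp\mathfrak g_{k+1}$. Then $M_k\to M_{k-1}$ is a principal torus bundle. Let $\Lambda_k\subset(\mathfrak g_k/\mathfrak g_{k+1})^*$ be the set of *nonzero* characters of its fibre.

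Let $\mathcal H_k$ be the space of smooth functions on $M_k$ with zero mean on each fibre. For $\xi\in\Lambda_k$, let $\mathcal H_\xi\subset\mathcal H_k$ consist of the $h$ with $R_{e^Z}h=e(\xi(Z))h$ for all $Z\in\mathfrak g_k$. Every smooth $h$ decomposes as
$$h=\mu(h)+\sum_kh_k,\qquad h_k=\sum_{\xi\in\Lambda_k}h_\xi .$$
The decomposition is orthogonal and commutes with right translations. Also $\|h_\xi\|_{C^n}\lesssim|\xi|^{-N}\|h\|_{C^{n+N}}$, so powers of $|\xi|$ can be absorbed into $\|\cdot\|_*$.

Given $Y_k\in\mathfrak g_{k-1}$ for $k\ge2$, define
$$\theta_\xi=\xi(X)\quad(\xi\in\Lambda_1),\qquad \theta_\xi=\xi([Y_k,X])\quad(\xi\in\Lambda_k,\ k\ge2).$$
The bilinear form $\xi([\cdot,\cdot])$ on $\mathfrak g_{k-1}\times\mathfrak g$ has norm $\gtrsim1$. In a ball, its absolute value is therefore at most $\varepsilon$ only on a set of measure $O(\sqrt\varepsilon)$. By Borel–Cantelli and Fubini, we can fix $b$ and the $Y_k$ so that almost every $X$ satisfies, for some $\gamma>0$,
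$$|\theta_\xi|\ge\gamma|\xi|^{-b}\quad\text{for all }\xi .\tag{D}$$

On $M_k$ write $Y=Y_k$ and $W=[Y,X]$. Then $W$ is central and acts on $\mathcal H_\xi$ as $2\pi i\theta_\xi$. The Campbell–Hausdorff formula gives
$$xe^{yY}e^{t(X+wY)}=xe^{tX}e^{(y+wt)Y}e^{(yt+wt^2/2)W}.\tag{1}$$

**Lemma 1.** *Let $k\ge2$, assume (D) on $\Lambda_k$, and let $h,h'\in\mathcal H_k$.*

*(a) If $\log a\in tX+\mathfrak g_2+O(1)$, then $|\langle R_ah,h'\rangle|\lesssim_N(1+|t|)^{-N}\|h\|_*\|h'\|_*$ for every $N$. Consequently*
$$\Sigma(h,h')=\int_{\mathbb R}\langle h\circ\phi_t,h'\rangle\,dt$$
*is a nonnegative Hermitian form, $\sigma^2(h)=\Sigma(h,h)=\sum_\xi\sigma^2(h_\xi)$, and $\|S_Th\|_2\lesssim\sqrt T\|h\|_*$. The constants are uniform for bounded $X$ and fixed $\gamma$.*

*(b) If $\sigma(h)=0$, then $h=Xu$ with $u$ smooth.*

*(c) $\sigma$ does not vanish identically on any $\mathcal H_\xi$.*

Part (b) is a form of a theorem of Flaminio and Forni [FF]. We include a short proof.

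*Proof.* (a) On $\mathcal H_\xi$ we have $YR_a=R_aY+2\pi i\,\xi([Y,\log a])R_a$, and $\xi([Y,\log a])=t\theta_\xi+O(|\xi|)$. Integrate by parts $N$ times along $Y$, use (D), and sum over $\xi$.

(b) By Cauchy–Schwarz, $\Sigma(h,\cdot)=0$. Hence, as distributions,
$$u:=-\int_0^\infty h\circ\phi_t\,dt=\int_{-\infty}^0h\circ\phi_s\,ds,\qquad Xu=h.$$
Let $P$ be a left-invariant differential operator. Then $P(h\circ\phi_t)=(P_th)\circ\phi_t$, where $P_th$ is a polynomial in $t$ with coefficients in $\mathcal H_k$. Let $\mathcal S=\int\chi(a)R_a\,da$, where $\chi$ is a smooth probability density supported near the identity. Using both formulas for $u$,
$$\|\mathcal SPu\|_2^2=-\int_0^\infty\!\!\int_{-\infty}^0\big\langle\mathcal S((P_th)\circ\phi_t),\mathcal S((P_sh)\circ\phi_s)\big\rangle\,ds\,dt .$$
Here $|t-s|=|t|+|s|$, so (a) bounds the right side independently of $\chi$. Thus $Pu\in L^2$ for all $P$, and $u$ is smooth.

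(c) By (a), a nonzero $h\in\mathcal H_\xi$ has a continuous, nonzero spectral density, whose value at $0$ is $\sigma^2(h)$. By (1), the functions $R_{e^{yY}}h$ realize all translates of this density. ∎

If (D) holds for all $k\ge1$, every element of $\mathcal H_1$ is a smooth coboundary, by Fourier series. So for all smooth $h$ with $\mu(h)=0$,
$$\|S_Th\|_2\lesssim\sqrt T\|h\|_*,\qquad\sigma^2(h)=\sum_{k\ge2}\sigma^2(h_k).\tag{2}$$

## 3. Many scales are good

Fix $k\ge2$. Given constants $\alpha,C_1,n_0$, call the scale $j\in\mathbb N$ *good at* $(x,X)$ if the following holds. For every $h\in\mathcal H_k$ with $\|h\|_{C^{n_0}}\le1$, the path $\beta(t)=2^{-j/2}S_{2^jt}h(x)$, $t\in[0,1]$, satisfies
$$|\beta(t)-\beta(t')|\le C_1|t-t'|^\alpha,\tag{G1}$$
$$\sigma(h)\le C_1\big(2^d\|\beta\|_\infty+2^{-\alpha d}\big)\quad\text{for all integers }1\le d\le j/10.\tag{G2}$$

**Proposition 2.** *For almost every $X$ there are $\alpha,C_1,n_0,c>0$ with the following property. For all large $j_0$, and all $x$ outside a set of measure $2^{-cj_0}$, at least $cj_0$ scales in $[j_0,1.01j_0]$ are good at $(x,X)$.*

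### 3.1. Set-up

We may replace $G$ by $G/\exp\mathfrak g_{k+1}$, so that $M=M_k$. Let $\mathcal K=\mathcal K(\gamma,R)$ be the set of $X$ with $|X|\le R$ that satisfy (D) on $\Lambda_2,\dots,\Lambda_k$. Constants in this section are uniform on $\mathcal K$.

For $\xi$ in these sets, $\theta_\xi$ *is unchanged by $X\mapsto X+wY$*. For $k=2$ this is because $[Y,Y]=0$. For $k\ge3$ it is because $Y\in\mathfrak g_2$.

The Laplacian of a left-invariant metric commutes with central translations. So the $L^2$ closure of $\mathcal H_k$ has an orthonormal basis of eigenfunctions, ordered by eigenvalue, whose $n$-th element lies in some $\mathcal H_{\xi_n}$. Put $\theta_n=\theta_{\xi_n}$. By Weyl's law, elliptic regularity and (D), both $|\theta_n|^{\pm1}$ and each $C^N$ norm of the $n$-th eigenfunction grow at most polynomially in $n$.

Let $\varphi_n$ be the $n$-th eigenfunction divided by a large fixed power of $n$. Only finitely many products of a norm of $\varphi_n$ with powers of $|\xi_n|$ and $|\theta_n|^{\pm1}$ occur below. We choose the power so that all of them are $\lesssim\lambda_n:=n^{-2}$. Then we choose $n_0$ so that every $h\in\mathcal H_k$ with $\|h\|_{C^{n_0}}\le1$ has an expansion
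$$h=\sum c_n\varphi_n,\qquad|c_n|\lesssim n^{-3}.\tag{3}$$
Put $\Sigma_{mn}=\Sigma(\varphi_m,\varphi_n)$. This is $O(\lambda_m\lambda_n)$.

Let $L=2^j$. For $v=(y,w)\in\mathbb R^2$, call $(Ly,L^2w)$ the *$j$-coordinates* of $v$, and let $|v|_j$ be their norm. For an interval $I\subset[0,1]$ define
$$\beta_n(I)=L^{-1/2}\int_{LI}\varphi_n(xe^{tX})\,e\big(\theta_n(yt+wt^2/2)\big)\,dt .$$
By (1), for small $v$ this approximates an ergodic integral at $(xe^{yY},X+wY)$.

Let $\mathcal D_d$ be the set of dyadic subintervals of $[0,1]$ of length $2^{-d}$, and let $\mathcal D_{\le d}=\mathcal D_0\cup\dots\cup\mathcal D_d$. Define the quadratic variations and their total error by
$$Q_d^{mn}(J)=\sum_{I\in\mathcal D_d,\ I\subset J}\beta_m(I)\overline{\beta_n(I)},\qquad
\mathcal E_{j,d}=\sum_{m,n\le2^d}\ \sum_{J\in\mathcal D_{\le d}}\big|Q_d^{mn}(J)-\Sigma_{mn}|J|\big|^2 .$$
These are functions of $(x,X,v)$.

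The next two lemmas rest on one identity. Given $t_1,\dots,t_4$, put
$$p_s=\theta_m(t_1^s-t_3^s)-\theta_n(t_2^s-t_4^s)\quad(s=1,2),\qquad z=(t_2-t_1)+(t_4-t_3).$$
Then
$$\theta_m(t_1-t_3)\,z=(t_2+t_4)p_1-p_2 .\tag{4}$$

### 3.2. A global estimate

**Lemma 3.** *There is $c_1>0$ such that, for $d\le2j/3$ and all $v$,*
$$\int_{\mathcal K}\int_M\mathcal E_{j,d}\,d\mu\,dX\lesssim2^{-d/2}+(1+|v|_j)^2\,2^{-c_1j}.$$

*Proof.* The quantity $Q_d^{mn}(J)$ is $L^{-1}$ times an integral in $(t_1,t_2)$ over the squares $LI\times LI$. These have side $\ell=L2^{-d}\ge L^{1/3}$. Put $H=L^{c_1}$. Split the integral into the near part $|t_1-t_2|\le H$ and two far parts.

*Near part.* Write $t_2=t$ and $t_1=t+s$. The integrand is $u_s(\phi_tx)\chi_s(t)$, where $u_s=(\varphi_m\circ\phi_s)\overline{\varphi_n}$ and
$$|\chi_s|=1,\qquad|\chi_s'|\lesssim(|\xi_m|+|\xi_n|)\,|v|_j/L .$$
Ergodic integrals of $u_s-\mu(u_s)$ of length at most $\ell$ have $L^2(M\times\mathcal K)$ norm $\lesssim H^C\lambda_m\lambda_n\sqrt\ell$. For the components in $\mathcal H_2,\dots,\mathcal H_k$ this is Lemma 1(a). For the component in $\mathcal H_1$, bound the Fourier coefficients uniformly in $X$ and use
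$$\int_{|X|\le R}\min(\ell,|\xi(X)|^{-1})^2\,dX\lesssim\ell .$$
Integration by parts in $t$ removes $\chi_s$ at the cost of a factor $1+|v|_j$.

Both $\mu(u_s)$ and $\Sigma_{mn}$ vanish unless $\xi_m=\xi_n$. In that case $\chi_s=1+O(|\theta_n||v|_jH/L)$, and $\mu(u_s)$ decays rapidly in $s$ and has integral $\Sigma_{mn}$. So the near part differs from $\Sigma_{mn}|J|$, in $L^2(M\times\mathcal K)$, by
$$\lesssim\lambda_m\lambda_n|J|\big(H^{-1}+(1+|v|_j)H^CL^{-1/6}\big)\lesssim\lambda_m\lambda_n|J|(1+|v|_j)/H,$$
if $c_1$ is small enough.

*Far parts.* By symmetry, consider $t_2-t_1>H$. By Fubini, it suffices to bound the mean square over $x$ and along a line $X_u=X+uY$, against a bump function $\chi(u)$. The modulating phases do not depend on $x$ or $u$. So this mean square is at most $L^{-2}\int|\mathcal I|\,dt_1\cdots dt_4$, where $(t_1,t_2)$ and $(t_3,t_4)$ range over the far region and
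$$\mathcal I=\iint\chi(u)\,\varphi_m(xe^{t_1X_u})\overline{\varphi_n(xe^{t_2X_u})}\;\overline{\varphi_m(xe^{t_3X_u})}\varphi_n(xe^{t_4X_u})\,d\mu\,du .$$
The quantities $\mathcal I$, $p_1$, $z$ and $t_1-t_3$ are invariant under a common translation of the times. So we may assume $t_1=0$. Then $\tau=|t_1-t_3|+z$ is at least $1$ and bounds every $|t_l|$.

By (1), differentiating the product of the four functions along $Y$ multiplies it by $2\pi ip_1$. It also adds terms in which one $\varphi$ is replaced by $Y\varphi$. Differentiating in $u$ multiplies the product by $\pi ip_2$ and adds such terms with coefficients $O(\tau)$. Three integrations by parts in either variable give
$$|\mathcal I|\lesssim\|\varphi_m\|_{C^3}^2\|\varphi_n\|_{C^3}^2\,(1+|p_1|+|p_2|/\tau)^{-3}.$$
By (4), $|\theta_m|\min(|t_1-t_3|,z)\le4|p_1|+2|p_2|/\tau$. Therefore
$$|\mathcal I|\lesssim\lambda_m^2\lambda_n^2\big[(1+|p_1/\theta_n|+|t_1-t_3|)^{-3}+z^{-3}\big].$$
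Integrate the first term over $(t_3,t_4)$, and then over the $(t_1,t_2)$ region, whose area is at most $L^22^{-d}|J|$. Integrate the second over $t_2>t_1+H$ and $t_4>t_3+H$, and then over $t_1,t_3\in LJ$. The mean square of the far part is thus
$$\lesssim\lambda_m^2\lambda_n^2\,(2^{-d}|J|+|J|^2/H).$$
Finally sum over $m,n,J$, using $\sum|J|=d+1$ and $\sum|J|^2\le2$. ∎

### 3.3. A local estimate

In this subsection $x,X,j$ are fixed, we drop the index $j$, and $v$ is written in $j$-coordinates. Thus
$$\beta_n(I)=\int_Ia_n(t)\,e(\theta_n(yt+wt^2/2))\,dt,$$
with $a_n$ independent of $v$.

Fix a probability density $\omega$ on $\mathbb R^2$ with $\omega(v)\asymp(1+|v|)^{-5}$ and with $\hat\omega$ supported in the unit disc. To obtain one, convolve $(1+|v|)^{-5}$ with a nonnegative band-limited Schwartz function. Put $\omega_N(v)=N^{-2}\omega(v/N)$. Then $\omega_N*\omega_{N'}\lesssim\omega_N$ for $N'\le N$.

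**Lemma 4.** *There is $B_0$ such that, for $1\le d\le d'<d''$ and $N\ge2^{B_0d''}$,*
$$\omega_N*\mathcal E_d\lesssim2^{-d/2}+\omega_N*\mathcal E_{d'}+8^{d'}\big(2^{-d''}+\omega_N*\mathcal E_{d''}\big).$$

*Proof.* Let $\mathbb E$ denote the average against a fixed translate of $\omega_N$. Let $d\le l<d'$. Write $I^-,I^+$ for the left and right halves of $I$, and put
$$C_l^{mn}(J)=\sum_{I\in\mathcal D_l,\ I\subset J}\beta_m(I^-)\overline{\beta_n(I^+)},\qquad\mathcal C_l=\sum_{m,n\le2^l}\sum_{J\in\mathcal D_{\le l}}|C_l^{mn}(J)|^2 .$$
Since $Q_l^{mn}-Q_{l+1}^{mn}=C_l^{mn}+\overline{C_l^{nm}}$, we have
$$(\mathbb E\mathcal E_l)^{1/2}\le(\mathbb E\mathcal E_{l+1})^{1/2}+2(\mathbb E\mathcal C_l)^{1/2}.\tag{5}$$
Put $q(J)=\sum_{n\le2^l}Q_{d''}^{nn}(J)$. Since $\sum\Sigma_{nn}\lesssim1$, Cauchy–Schwarz gives
$$\sum_{J\in\mathcal D_s}q(J)^2\lesssim2^{-s}+2^l\mathcal E_{d''}\qquad(s\le d'').\tag{6}$$

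Expand $C_l^{mn}(J)$ as a sum of terms $\beta_m(P)\overline{\beta_n(P')}$, where $P,P'\in\mathcal D_{d''}$, $P\subset I^-$ and $P'\subset I^+$.

First consider the terms in which $P$ and $P'$ are not adjacent. Two of them, indexed by $(P_1,P_2)$ and $(P_3,P_4)$, are orthogonal for $\mathbb E$ unless there are $t_s\in P_s$ with $|p_1|\le1/N$ and $|p_2|\le2/N$. As $z\ge2^{1-d''}$, (4) then gives
$$|\theta_m||t_1-t_3|\le2\cdot2^{d''}/N,\qquad|\theta_n||t_2-t_4|\le3\cdot2^{d''}/N .$$
Recall that $|\theta_m|,|\theta_n|\ge2^{-Cd''}$. For large $B_0$, both time differences are therefore less than $2^{-d''}$. So each term is orthogonal to all but at most nine terms. After summation over $m,n$, the mean square of this part of $C_l^{mn}(J)$ is at most
$$9\,\mathbb E\sum_{I\in\mathcal D_l,\ I\subset J}q(I)^2 .$$

There are at most $2^l$ terms with $P$ and $P'$ adjacent. By Cauchy–Schwarz, their contribution, summed over $m,n$, is at most
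$$2^l\,\mathbb E\sum_{P\in\mathcal D_{d''},\ P\subset J}q(P)^2 .$$

Summing over $J$ and using (6), we obtain
$$\mathbb E\mathcal C_l\lesssim(l+1)\big[2^{-l}+4^l(2^{-d''}+\mathbb E\mathcal E_{d''})\big].$$
Now sum (5) over $d\le l<d'$. ∎

Put $a=\min(1/4,c_1/2)$. Fix an integer $A\ge4/a$ and a large integer $B\ge AB_0$. Let $N_d=2^{Bd}$ and
$$\mathcal U_d=(\omega_{N_d}+\omega_{1/N_d})*\sum_{l=d}^{Ad}2^{al}\mathcal E_l .$$
This function has three properties.

- **(U1)** $2^{ad}\mathcal E_d\lesssim\mathcal U_d$.
- **(U2)** $\mathcal U_d(v)\asymp\mathcal U_d(v')$ if $|v-v'|\le2/N_d$.
- **(U3)** If $\mathcal U_{2Ad}(v)\le1$, then $\omega_{N_{2Ad}}*\mathcal U_d(v)\lesssim2^{-d/4}$.

For (U1), note that for large $B$ each $F=Q_d^{mn}(J)-\Sigma_{mn}|J|$ occurring in $\mathcal E_d$ has Fourier support in the disc of radius $N_d$. So $F$ is reproduced by a Schwartz kernel at scale $1/N_d$, which gives $|F|^2\lesssim\omega_{1/N_d}*|F|^2$. Property (U2) follows from $\omega\asymp(1+|v|)^{-5}$.

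For (U3), apply Lemma 4 with $d'=2Ad$, $d''=Ad'$ and $N=N_{d'}$. The hypothesis gives $\omega_N*\mathcal E_{d'}(v)\le2^{-ad'}$ and $\omega_N*\mathcal E_{d''}(v)\le2^{-4d'}$. Hence
$$\omega_N*\mathcal E_l(v)\lesssim2^{-l/2}+2^{-2aAd}\qquad(d\le l\le Ad).$$
Multiply by $2^{al}$, sum over $l$, and use $\omega_N*\omega_{N'}\lesssim\omega_N$.

### 3.4. Large deviations

We restore the index $j$ and the original coordinates for $v$. Put
$$K=2AB,\qquad D=\lfloor\varepsilon j_0\rfloor,\qquad\mathcal J=\{j_0+1,\dots,j_0+D\},$$
where $\varepsilon<1/100$ is small in terms of the preceding constants. Let $\mathcal F_l$ be the partition of $\mathbb R^2$ into dyadic rectangles of size $2^{-l}\times4^{-l}$. Let $v$ be uniformly distributed in the atom of $\mathcal F_{j_0-KD}$ with lower left corner $0$. Then $|v|_j\lesssim4^{(K+1)D}$ for $j\in\mathcal J$.

Consider the event that, for all $j\in\mathcal J$,
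$$\mathcal U_{j,d}\le1\quad(D<d\le2AD),\qquad\mathcal E_{j,d}\le2^{-ad}\quad(D<d\le2j/3).\tag{7}$$
Apply Lemma 3 and Markov's inequality, noting that $\omega$ has finite second moment. For small $\varepsilon$, the set of $(x,X,v)$ where (7) fails has measure
$$\lesssim j_0^2\,(2^{-D/4}+2^{CD-c_1j_0/2})\lesssim2^{-cj_0}.$$

Now fix $(x,X)$. For $j\in\mathcal J$ and $1\le d\le D$, let $\mathcal B_{j,d}$ be the union of the atoms of $\mathcal F_{j+Kd}$ that contain a point where $\mathcal U_{j,d}>1\ge\mathcal U_{j,2Ad}$. We claim that
$$\mathbb P(\mathcal B_{j,d}\mid\mathcal F_{j-Kd})\le C_22^{-d/4}.\tag{8}$$
In $j$-coordinates, an atom of $\mathcal F_{j-Kd}$ is tiled by dyadic squares of side $2^{Kd}=N_{2Ad}$. A square meeting $\mathcal B_{j,d}$ contains a point where $\mathcal U_{j,2Ad}\le1$. By (U3), the average of $\mathcal U_{j,d}$ on that square is $\lesssim2^{-d/4}$. By (U2), $\mathcal U_{j,d}\gtrsim1$ on $\mathcal B_{j,d}$. This proves (8).

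Let $d_0$ be a large constant. Call $j$ *defective* if $v\in\mathcal B_{j,d}$ for some $d\in[d_0,D]$. Suppose that at least $D/2$ scales are defective. Vitali's covering lemma then gives pairs $(j,d)$ with $v\in\mathcal B_{j,d}$ such that the intervals $[j-Kd,j+Kd]$ are disjoint and $\sum d\ge D/(14K)$.

For a given family of this kind, successive conditioning and (8) bound the probability by $\prod C_22^{-d/4}$. The sum over all families is at most
$$2^{-D/(112K)}\Big(1+C_2\sum_{d\ge d_0}2^{-d/8}\Big)^D\le2^{-cD},$$
if $d_0$ is large enough.

Suppose that (7) holds and $j$ is not defective. Then $\mathcal U_{j,d}\le1$ for all $d\in[d_0,D]$, because the largest exception would give $v\in\mathcal B_{j,d}$. By (U1) and (7),
$$\mathcal E_{j,d}\lesssim2^{-ad}\qquad(d_0\le d\le2j/3).\tag{9}$$
Thus, outside a set of $(x,X,v)$ of measure $\lesssim2^{-cj_0}$, at least $D/2$ scales $j\in\mathcal J$ satisfy (9).

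### 3.5. Proof of Proposition 2

We show that (9) makes $j$ good at $(x',X')=(xe^{yY},X+wY)$, with $\alpha=a/4$.

Let $I\in\mathcal D_d$ with $d\ge\max(d_0,\log_2n)$. If $d\le2j/3$, then $|\beta_n(I)|^2=Q_d^{nn}(I)\lesssim|I|^{a/2}$ by (9). If $d>2j/3$, then trivially $|\beta_n(I)|\lesssim\sqrt L|I|\le|I|^{1/4}$. By subdivision, $|\beta_n(I)|\lesssim n|I|^\alpha$ for every dyadic interval, and hence for every interval.

Take $h$ as in (3) and put $\tilde\beta(t)=\sum c_n\beta_n([0,t])$. The last bound shows that $\tilde\beta$ satisfies (G1). Truncating the expansion to $n\le2^d$ changes both $\tilde\beta$ and $\sigma(h)$ by $O(2^{-d})$. Apply (9) with $J=[0,1]$:
$$\sum_{I\in\mathcal D_d}\Big|\sum_{n\le2^d}c_n\beta_n(I)\Big|^2=\sigma^2\Big(\sum_{n\le2^d}c_n\varphi_n\Big)+O(2^{-ad/2}).$$
Hence $\sigma(h)\lesssim2^{d/2}\|\tilde\beta\|_\infty+2^{-\alpha d}$ for $d_0\le d\le j/10$. For $d<d_0$ this bound is trivial.

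By (1), the true path $\beta$ at $(x',X')$ differs from $\tilde\beta$ by a function that vanishes at $0$ and has Lipschitz constant $\lesssim|v|_jL^{-1/2}\lesssim L^{-1/4}$. By (1) and Lemma 1(a), replacing $X$ by $X'$ changes $\sigma^2(h)$ by $O(|w|H^3+1/H)$, for any $H\ge1$. Since $|w|\le1/L$, it changes $\sigma(h)$ by $O(L^{-1/8})$. These errors are harmless for $d\le j/10$. So (G1) and (G2) hold at $(x',X')$ with a uniform $C_1$.

For each $v$, the map $(x,X)\mapsto(x',X')$ preserves measure. The image of $M\times\mathcal K(\gamma,R)$ contains $M\times\mathcal K(\gamma,R-1)$. So the points of the latter set with fewer than $D/2$ good scales in $\mathcal J$ have measure $\lesssim2^{-cj_0}$. Markov's inequality and Borel–Cantelli give the conclusion for almost every $X\in\mathcal K(\gamma,R-1)$. Let $\gamma\to0$ and $R\to\infty$. ∎

**In Sections 4 and 5, $X$ satisfies (D) for all $k\ge1$ and the conclusion of Proposition 2 for all $k\ge2$.** This is the full measure set of Theorem A.

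## 4. Ergodic integrals are rarely small

**Lemma 5.** *Let $U$ be a power of $2$, let $E\subset[0,U]$ be compact, and let $0<\kappa<1$. Say that $s\in E$ sees a hole at scale $j$, where $1\le2^j\le U$, if $[s,s+2^j]$ contains an interval of length $\kappa2^j$ disjoint from $E$. The points that see holes at $N$ or more scales have measure at most $2^{1-c(\kappa)N}U$, with $c(\kappa)>0$.*

*Proof.* Let $\mathcal G$ be the family of dyadic intervals $I$ containing a point that sees a hole at scale $\log_2|I|$. Assign to $I$ the middle third of such a hole. It lies in $3I$, and its points are at distance between $\kappa|I|/3$ and $|I|$ from $E$. So these middle thirds have bounded overlap. Hence, for some integer $C_\kappa$ and every dyadic $J$,
$$\sum_{I\in\mathcal G,\ I\subset J}|I|\le C_\kappa|J| .$$
The points lying in at least $2C_\kappa$ of these subintervals therefore fill at most half of $J$. Iterate, as in the John–Nirenberg lemma. ∎

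**Proposition 6.** *If $k\ge2$, $g\in\mathcal H_k$ and $\sigma(g)>0$, then $\mu(|S_Tg|\le2T^{2/5})\lesssim T^{-c}$.*

*Proof.* We first decouple the two ends of the orbit segment; compare [AFU]. Choose $\xi$ with $\sigma(g_\xi)>0$. For $0\le y\le1/(2|\theta_\xi|)$, put $F_y=R_{\exp(yY/T)}S_Tg$. By (1) and (2),
$$XF_y=R_{\exp(yY/T)}\Big(g\circ\phi_T-g-\frac yTS_T(Wg)\Big)=(R_{e^{yW}}g)\circ\phi_T-g+O_{L^2}(T^{-1/2}).$$
Suppose $|y-y'|\ge T^{-0.01}$, and put
$$F=(F_y-F_{y'})\circ\phi_{-T},\qquad h=R_{e^{yW}}g-R_{e^{y'W}}g .$$
Then $\|XF-h\|_2\lesssim T^{-1/2}$. Considering the component $h_\xi$ shows that $\sigma(h)\asymp\|h\|_{C^{n_0}}\asymp|y-y'|$.

We claim that, uniformly in such $y,y'$,
$$\mu(|F|\le4T^{2/5})\lesssim T^{-c}.\tag{10}$$
This suffices. The sets $E_y=\{|F_y|\le2T^{2/5}\}$ all have the measure $p$ that we want to bound. By Cauchy–Schwarz, $p^2$ is at most the average of $\mu(E_y\cap E_{y'})$ over $y,y'$. By (10), this average is $\lesssim T^{-0.01}+T^{-c}$.

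To prove (10), take $j_0=\lfloor0.85\log_2T\rfloor$ and a power of two $U\asymp T^{0.86}$. By Markov's inequality, outside a set of $x$ of measure $\lesssim T^{-0.04}$,
$$\int_0^U|XF-h|(\phi_sx)\,ds\le T^{2/5}.$$
For such $x$ let $E=\{s\in[0,U]:|F(\phi_sx)|\le4T^{2/5}\}$. Then
$$\Big|\int_s^{s'}h(\phi_tx)\,dt\Big|\le9T^{2/5}\qquad(s,s'\in E).$$

Suppose $s\in E$ and $j\in[j_0,1.01j_0]$ is good at $\phi_sx$. Apply (G2), with a fixed large $d$, and then (G1) to $h/\|h\|_{C^{n_0}}$. For a constant $\kappa>0$, we obtain an interval of length $\kappa2^j$ in $[s,s+2^j]$ whose points $s'$ satisfy
$$\Big|\int_s^{s'}h(\phi_tx)\,dt\Big|\gtrsim|y-y'|\,2^{j/2}\gtrsim T^{0.415}.$$
For large $T$ this interval misses $E$, so $s$ sees a hole at scale $j$.

By Lemma 5, the $s\in E$ for which $\phi_sx$ has at least $cj_0$ such good scales have measure $\lesssim UT^{-c}$. By Proposition 2, the remaining $s$ have measure $\lesssim UT^{-c}$ on average over $x$. Integrating over $x$ gives (10). ∎

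## 5. Proof of Theorem A

Write $\psi_t(x)=\phi_\tau(x)$, where $\tau=\tau(x,t)$ solves $S_\tau f(x)=t$. Then $|\tau-t|\le|S_tf-t|/\min f$. So (2) gives, for $t\ge1$,
$$\|\tau-t\|_2\lesssim\sqrt t,\qquad\|S_\tau h\|_2\lesssim\sqrt t\,\|h\|_*\quad\text{if }\mu(h)=0.\tag{11}$$
Note that $\int_0^th\circ\psi_s\,ds=S_\tau(fh)$. Implicit differentiation shows that each $C^n$ norm of $\psi_t$ grows at most polynomially in $t$.

By expansion in eigenfunctions, (Mix$_r$) extends from products $h_1\otimes\dots\otimes h_r$ to all $F\in C^\infty(M^r)$, with error $\lesssim\Delta^{-c}\|F\|_*$. The statement (Mix$_1$) is trivial.

### 5.1. Shearing

**Proposition 7.** *If $f$ is a function on $M_k$ and $\sigma(f_k)>0$, then the time change on $M_k$ satisfies (Mix$_r$) for all $r$.*

*Proof.* Write $M=M_k$. Choose $Z\in\mathfrak g_k$ such that $g=Zf\in\mathcal H_k$ has $\sigma(g)>0$. Put
$$v_t=-S_\tau g=-\int_0^t(g/f)\circ\psi_s\,ds .$$
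Since $Z$ is central, differentiating $S_\tau f=t$ gives $Z\tau=v_t/(f\circ\psi_t)$. Hence
$$Z(h\circ\psi_t)=(Zh)\circ\psi_t+v_t\,(Vh)\circ\psi_t,\qquad Zv_t=-S_\tau(Zg)-v_t\,(g/f)\circ\psi_t.\tag{12}$$
We claim that
$$|Vv_t|\lesssim1,\qquad\|Zv_t\|_2\lesssim\sqrt t,\qquad\mu(|v_t|\le t^{2/5})\lesssim t^{-c}.\tag{13}$$
The first bound is clear, and the second follows from (11) and (12).

For the third, (11) gives $|\tau-t|\le t^{0.55}$ outside measure $O(t^{-0.1})$. Cover $[-t^{0.55},t^{0.55}]$ by a grid of spacing $t^{0.4}/(2\|g\|_\infty)$. At each of its $O(t^{0.15})$ points $u$, (2) gives $\mu(|S_ug|>t^{0.4}/2)\lesssim t^{-0.25}$. So $|S_\tau g-S_tg|\le t^{0.4}$ outside measure $O(t^{-0.1})$. Proposition 6 completes the proof of (13).

Assume (Mix$_1$), …, (Mix$_r$). Consider times $0=t_0<t_1<\dots<t_r=T$ with gaps at least $\Delta$, and real functions $h_0,\dots,h_r$ with $\|h_l\|_*\le1$. By the induction hypothesis we may assume that $\nu(h_l)=0$ for all $l$. Put
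$$\Psi x=(\psi_{t_1}x,\dots,\psi_{t_r}x),\quad\mathbf v=(v_{t_1},\dots,v_{t_r}),\quad\rho=(T^{2/3}+|\mathbf v|^2)^{-1/2},\quad\mathbf b=\rho\mathbf v .$$
Then $|\mathbf b|\le1$ and $|Z\rho|+\rho|Z\mathbf b|\lesssim T^{-2/3}|Z\mathbf v|$. By (13),
$$|V\mathbf b|\lesssim T^{-1/3},\qquad\int(\rho+|Z\rho|+\rho|Z\mathbf b|)\,d\mu\lesssim T^{-1/6},\qquad\nu(|\mathbf b|<\tfrac12)\lesssim T^{-c}.\tag{14}$$

*Step 1: averaging in the direction of the shear.* Let $H\ge1$. For $\mathbf y\in M^r$ and $0\le u\le H$ put
$$\Theta_u(\mathbf y,\mathbf b)=\prod_{l=1}^rh_l(\psi_{ub_l}y_l),\qquad I(u)=\int h_0(x)\,\Theta_u(\Psi x,\mathbf b(x))\,d\nu .$$
We must bound $I(0)$. By (12),
$$\rho\,Z[\Theta_u(\Psi,\mathbf b)]=(\partial_u\Theta_u)(\Psi,\mathbf b)+O\big(H^C(\rho+\rho|Z\mathbf b|)\big).$$
Since $\int Z[\rho fh_0\Theta_u(\Psi,\mathbf b)]\,d\mu=0$, (14) gives $|I'(u)|\lesssim H^CT^{-1/6}$. Put $\Phi=\big(\frac1H\int_0^H\Theta_u\,du\big)^2$. By Cauchy–Schwarz,
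$$|I(0)|^2\lesssim\int\Phi(\Psi x,\mathbf b(x))\,d\nu+H^CT^{-1/3}.\tag{15}$$

*Step 2: the product measure.* Put $\bar\Phi(\mathbf b)=\int\Phi(\cdot,\mathbf b)\,d\nu^r$. Then
$$\bar\Phi(\mathbf b)=H^{-2}\int_0^H\!\!\int_0^H\prod_{l=1}^r\langle h_l\circ\psi_{(u-u')b_l},h_l\rangle_\nu\,du\,du'.$$
This is $\lesssim H^{-c}$ whenever some index $l$ has both $\nu(h_l)=0$ and $|b_l|\ge1/(2\sqrt r)$. For $r=1$ use (11), and for $r\ge2$ use (Mix$_2$). In particular $\bar\Phi(\mathbf b)\lesssim H^{-c}$ for $|\mathbf b|\ge1/2$.

Let $A_RF$ be the average of $F\in C^\infty(M^r)$ over time $R$ along the diagonal flow. Take $\mathbf b=(1,\dots,1)$ in the same bound and expand $F$ into products. This gives
$$\|A_RF\|_{L^2(\nu^r)}\lesssim R^{-c}\|F\|_*\quad\text{if }\nu^r(F)=0.\tag{16}$$

*Step 3: $\Psi x$ is almost independent of $\mathbf b(x)$.* Let $\nu^r(F)=0$ and $\|F\|_*\le1$. Let $\chi$ be a function on $\mathbb R^r$ with $\|\chi\|_{C^1}\le1$. By invariance of $\nu$ and (14),
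$$\int F(\Psi x)\chi(\mathbf b(x))\,d\nu=\int(A_RF)(\Psi x)\chi(\mathbf b(x))\,d\nu+O(RT^{-1/3}).$$
By (Mix$_r$) and (16), $\int|A_RF|^2\circ\Psi\,d\nu\lesssim R^{-c}+R^C\Delta^{-c}$. Taking $R$ to be a small power of $\Delta$ shows that the left side above is $O(\Delta^{-c})$.

Now cut off $\Phi-\bar\Phi$ smoothly outside $|\mathbf b|\le1$ and expand it in a Fourier series in $\mathbf b$. Applying the last estimate to each term yields
$$\int\Phi(\Psi x,\mathbf b(x))\,d\nu=\int\bar\Phi(\mathbf b(x))\,d\nu+O(H^C\Delta^{-c}).$$
Together with (14), (15) and Step 2, this gives $|I(0)|^2\lesssim H^{-c}+H^C\Delta^{-c}$. Taking $H$ to be a small power of $\Delta$ proves (Mix$_{r+1}$). ∎

### 5.2. Lifting

**Proposition 8.** *Let $f$ be a function on $M_{k-1}$. If the time change on $M_{k-1}$ satisfies (Mix$_r$), so does the time change on $M_k$.*

*Proof.* Since $Wf=0$, (1) gives $Y\tau=-S_\tau(Yf)/(f\circ\psi_t)$. Let $h\in\mathcal H_\xi$ with $\xi\in\Lambda_k$. By (11),
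$$Y(h\circ\psi_t)=(Yh)\circ\psi_t+\tau\,(Wh)\circ\psi_t+Y\tau\,(Xh)\circ\psi_t=2\pi i\theta_\xi t\;h\circ\psi_t+O_{L^2}(\sqrt t\|h\|_*).$$
Integrate against $f\bar h\,d\mu$ and use (D). This gives $|\langle h\circ\psi_t,h\rangle_\nu|\lesssim t^{-1/2}\|h\|_*^2$.

It suffices to prove (Mix$_r$) when each $h_l$ transforms by a character of the fibre and at least one of these characters is nonzero. Then $\prod\nu(h_l)=0$. The flow commutes with fibre translations, so $(h_l\circ\psi_u)\overline{(h_l\circ\psi_{u'})}$ is a function on $M_{k-1}$. By invariance of $\nu$, Cauchy–Schwarz and the hypothesis,
$$\begin{aligned}\Big|\int\prod_lh_l\circ\psi_{t_l}\,d\nu\Big|^2&\le\frac1{H^2}\iint_{[0,H]^2}\int\prod_l\big[(h_l\circ\psi_u)\overline{(h_l\circ\psi_{u'})}\big]\circ\psi_{t_l}\,d\nu\,du\,du'\\&\lesssim\big(H^{-1/2}+H^C\Delta^{-c}\big)\prod_l\|h_l\|_*^2 .\end{aligned}$$
Take $H$ to be a small power of $\Delta$ and sum over characters. ∎

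### 5.3. Conclusion

The limit $\sigma^2(f)$ exists by (2). If it is zero, every $f_k$ is a smooth coboundary, by Fourier series for $k=1$ and by Lemma 1(b) for $k\ge2$. This proves part 1.

Otherwise let $k\ge2$ be the largest index with $\sigma(f_k)>0$. The function $\tilde f=1+f_1+\dots+f_k$ is the conditional expectation of $f$ on $M_k$, so it is positive. By Propositions 7 and 8, its time change $\tilde\psi$ on $M$ satisfies (Mix$_r$) for all $r$.

By Lemma 1(b), $f-\tilde f=Xu$ with $u$ smooth, and we may take $u$ real. The map $x\mapsto\tilde\psi_{u(x)}(x)$ conjugates $\psi$ to $\tilde\psi$ and has the smooth inverse $x\mapsto\psi_{-u(x)}(x)$. By unique ergodicity it carries $f\mu$ to $\tilde f\mu$. This proves part 2. ∎

## 6. Proof of Theorem B

Let $\mathfrak g=\mathbb R^4\oplus\mathbb RZ$, with $[u,u']=\Omega(u,u')Z$, where $\Omega$ is twice the standard symplectic form. Let $\Gamma=\exp(\mathbb Z^4\oplus\mathbb ZZ)$. If $x\in M$ projects to $\bar x\in\mathbb T^4$ and $u\in\mathbb Z^4$, then $xe^u=xe^{\Omega(\bar x,u)Z}$.

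**The generator.** Choose independent $u_0,u_1\in\mathbb Z^4$ with $\Omega(u_0,u_1)=0$, and a large integer $q_1$. Define
$$q_{l+1}=q_l^{10},\qquad u_{l+1}=q_l^9u_l+r_l,$$
where $r_l\in\mathbb Z^4$ satisfies $|r_l|\le C|u_l|$ and $\Omega(u_l,r_l)=0\ne\Omega(u_{l-1},r_l)$. Such a vector exists because the symplectic orthogonal $u_l^\perp$ is spanned by integer vectors of length $O(|u_l|)$ and differs from $u_{l-1}^\perp$.

We have $\Omega(u_l,u_{l+1})=0$. Moreover $u_{l-1}^\perp$ contains $u_{l-2},u_{l-1},u_l$ but not $u_{l+1}$. So any four consecutive vectors are independent. The limit $X=\lim u_l/q_l$ exists, and
$$|q_lX-u_l|\lesssim q_l^{-8},\qquad|\Omega(X,u_l)|=|\Omega(X-u_{l+1}/q_{l+1},u_l)|\lesssim q_l^{-89}.\tag{17}$$

This $X$ is Diophantine. Given $\xi\in\mathbb Z^4\setminus\{0\}$, take the least $l$ with $q_l\ge C|\xi|$. Some $l'\in[l,l+3]$ has $|\xi\cdot u_{l'}|\ge1$. By (17), $|\xi\cdot X|\ge1/(2q_{l'})\gtrsim|\xi|^{-10^4}$.

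Consequently the elements of $\mathcal H_1$ are smooth coboundaries. Lemma 1 applies with any $Y$ such that $\Omega(Y,X)\ne0$. By Lemma 1(c), some time changes have $\sigma(f)>0$ and so are not smoothly trivial. It remains to show that every $h\in\mathcal H_2$ is a measurable coboundary.

**The transfer function.** Let $\chi$ be smooth, equal to $1$ on $(-\infty,\frac12]$ and to $0$ on $[1,\infty)$. Put $\eta(t)=\chi(t/2)-\chi(t)$ and
$$U_L=-\int_0^\infty\chi(t/L)\,h\circ\phi_t\,dt,\qquad\text{so that}\qquad U_L-U_{2L}=\int\eta(t/L)\,h\circ\phi_t\,dt .$$
For large $L$, choose $l$ with $q_l^2\le L<q_l^{20}$. Write $q=q_l$, $u=u_l$ and $\delta=qX-u$. For $0\le t<q$ and $N\in\mathbb Z$,
$$\phi_{t+Nq}(x)=\phi_t(x)\exp\Big(N\delta+\big[N\Omega(\bar x,u)+(Nt+N^2q/2)\,\Omega(X,u)\big]Z\Big).$$
Let $h^{(n)}$ be the component of $h$ with central character $n\ne0$. Then
$$\eta\Big(\frac{t+Nq}L\Big)h^{(n)}(\phi_{t+Nq}x)=e\big(nN\Omega(\bar x,u)\big)F(N),$$
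where $F$ is a smooth function of the real variable $N$, supported in $|N|\le2q^{19}$. By (17) and $q/L\le1/q$, its derivatives satisfy $|F^{(s)}|\lesssim_sq^{-s}$ for every $s$.

If $\operatorname{dist}(n\Omega(\bar x,u),\mathbb Z)\ge q^{-1/2}$, Poisson summation shows that the sum over $N$ is $O(q^{-3})$. This condition holds for all $0<|n|\le q^{1/4}$ outside a set of $x$ of measure $O(q^{-1/4})$. By smoothness, the components with $|n|>q^{1/4}$ contribute $O(q^{-1})$ to $U_L-U_{2L}$. Integrating over $t$ and summing over $n$, we get
$$|U_L-U_{2L}|\lesssim q^{-1}\quad\text{outside a set of measure }O(q^{-1/4}).$$

Since $q>L^{1/20}$, Borel–Cantelli shows that $U_{2^j}$ converges almost everywhere to a function $U$. By unique ergodicity,
$$XU_L=h+\frac1L\int\chi'(t/L)\,h\circ\phi_t\,dt\longrightarrow h$$
uniformly. Hence $U\circ\phi_s-U=S_sh$ almost everywhere, for every $s$. ∎
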